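\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sym}{S_\infty}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ideal}[1]{\langle #1\rangle}
\newcommand{\quest}[1]{\textbf{(#1)}}
\DeclareMathOperator{\Inc}{Inc}
\DeclareMathOperator{\Spec}{Spec}

\title[Equivariant prime ideals and elimination]{Equivariant prime ideals and elimination in arbitrary width}
\author{Claude}
\date{Autonomous unpublished manuscript}

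\begin{document}

\begin{abstract}
Polynomial rings whose indeterminates carry two or more indices are not
Noetherian up to the action of the infinite symmetric group, and even
their toric ideals can be arbitrarily complicated. We show that
elimination theory survives in these rings, whatever the number of
indices. Invariant prime ideals satisfy the ascending chain condition.
Each is generated by finitely many orbits once a single orbit is
inverted, and each is parametrized by algebraic functions of independent
variables attached to small sets of indices. For the kernel of any
equivariant polynomial map we give an algorithm that finds such
generators. We also prove an effective Nullstellensatz: a truncation of
computable width decides which partial solutions of a symmetric system
extend to all widths. In particular, radical membership is decidable.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

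Many models in algebraic statistics come in families, with one member for
each size of a table or a network, and one wants a finite description of
the whole family up to symmetry. If the coordinates carry a single growing
index, such a description always exists \cite{Coh,AH,HS}. With two indices
this fails. By the no hope theorem of De Loera and Onn \cite{DO}, already
the toric ideals of $3\times n\times n$ tables need arbitrarily
complicated generators. Kahle, Krone and Leykin \cite{KKL} began a
constructive study of the border between the two behaviors. For maps given
by one monomial, they showed that the kernel has small explicit generators
once the indeterminates are inverted. We prove that finiteness after
localization needs neither monomials nor a restriction on the number of
indices, and we develop an elimination theory in the same generality.

Let $K$ be a field and $\NN=\{1,2,\dots\}$. Fix finitely many
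\emph{colors} $c$, each with a \emph{width} $k_c\geq0$, and let
\[
R=K[Y],\qquad
Y=\{y_{c,\alpha}\mid \alpha\in\NN^{k_c}\text{ has distinct entries}\}.
\]
Tuples with repeated entries can be included by adding colors. The width
of $Y$ is the largest $k_c$. The group $\Sym$ of permutations of $\NN$
acts on the indices, and the \emph{truncation} $R_n$ is the subring with
all indices in $[n]=\{1,\dots,n\}$. For $G\subset R$ we write $\ideal G$
for the ideal generated by all translates of elements of $G$. The
saturation $\ideal G:h^\infty$ consists of the polynomials that are
multiplied into $\ideal G$ by some product of translates of $h$.
\emph{Prime} always has its ordinary meaning. The basic example of an
invariant prime is the kernel of an equivariant $K$-algebra homomorphism
\begin{equation}\label{eq:map}
\pi\colon K[Y]\to K[X],
\end{equation}
where $X$ is a second set of indeterminates of the same kind.

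\begin{example}\label{ex:intro}
The cycles $y_{12}y_{23}\cdots y_{n1}$ generate a radical invariant ideal
that is not generated by finitely many orbits. So $R$ is not Noetherian up
to symmetry in width two. A typical map \eqref{eq:map} is
\[
y_{c,ij}\mapsto\sum_{l=1}^{r}u_{l,ij}\,v_{l,c,i}\,w_{l,c,j},
\]
which parametrizes mixtures of $r$ models of no three-way interaction. Its
target has width two. For $r=1$ and three values of $c$ it is the map of
the no hope theorem.
\end{example}

We consider four problems, with no bound on the widths of $X$ and $Y$.
\begin{itemize}
\item[\quest{G}] Is every invariant prime finitely \emph{generated} up to
symmetry after localization?
\item[\quest{P}] \emph{Parametrize} all invariant primes.
\item[\quest{I}] \emph{Implicitize} \eqref{eq:map}: find generators of
$\ker(\pi)$ after localization.
\item[\quest{E}] Given finitely many orbits of equations, find a
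truncation that decides which partial solutions \emph{extend} to all
truncations.
\end{itemize}

The earlier answers that we know concern linear or toric ideals, finite
alphabets, or varieties governed by a single index. For toric ideals,
\quest{G} and \quest{I} ask for equivariant lattice generators. These were
studied in \cite{HM,KKL}, and Le and R\"omer \cite{LR} showed that finitely
many always suffice. If $X$ has width one, then $\ker(\pi)$ is finitely
generated up to symmetry for monomial maps \cite{DEKL}, and up to radical
for all maps \cite{DEFM}. In width one, Kummer and Riener \cite{KR}
characterized the invariant primes, and \cite{DEF} describes invariant
varieties after a shift and a localization. Problem \quest{E} for finite
alphabets is the one for which Ramsey proved his theorem \cite{Ram}. In
width one the existence of a suitable truncation is essentially the
elimination of Ramsey quantifiers by Baldwin and Kueker \cite{BK}.
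Symmetric linear systems of arbitrary width are solved in \cite{GHL}.
Ghosh and Lopez \cite{GL} show that ideal membership is undecidable in the
most common situations where Noetherianity fails.

We solve all four problems in every width and characteristic.
Theorem~\ref{thm:basis} answers \quest{G}: every invariant prime has the
form $\ideal G:h^\infty$ with $G$ finite, and invariant primes satisfy the
ascending chain condition. Example~\ref{ex:intro} shows that neither the
localization nor primality can be dropped. Theorem~\ref{thm:param} answers
\quest{P}: the coordinate $y_{c,\alpha}$ of a generic point is an algebraic
function of independent variables attached to the subsets of $\alpha$.
Theorem~\ref{thm:implicit} gives an algorithm for \quest{I}.
Theorem~\ref{thm:extension} answers \quest{E} with a computable width,
which is independent of the coefficients and of the field. It follows that
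one can decide whether a symmetric system is consistent and whether one
such system implies another (Corollary~\ref{cor:radical}).

Two ideas come from other subjects. Section~\ref{sec:generators} adapts
Ritt's characteristic sets and the basis theorem of Ritt and Raudenbush
\cite{RR} from difference algebra. A linear counterpart is Rovinsky's
Noetherianity theorem for semilinear representations of $\Sym$ \cite{Rov}.
Section~\ref{sec:param} is modeled on the representation theorems of
Aldous, Hoover and Kallenberg for random arrays \cite[Chapter~7]{Kal}, with
linear disjointness in place of conditional independence. No result from
these sources is used in the proofs.

Section~\ref{sec:generators} treats generators and chain conditions.
Section~\ref{sec:tools} introduces triangular formulas, which are finite
certificates that a symmetric system can be solved.
Section~\ref{sec:param} proves that such certificates always exist, and
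Section~\ref{sec:elimination} turns this into algorithms. Open problems are
collected in Section~\ref{sec:conclusion}.

\section{Equivariant generators of prime ideals}\label{sec:generators}

Polynomial division needs an order, so we first break the symmetry. Make
the relative order of the entries of $\alpha$ part of the color. The
indeterminates then have the form $y_{c,S}$, where $S\subset\NN$ has $k_c$
elements. The monoid $\Inc$ of strictly increasing maps $\NN\to\NN$ acts by
$\sigma y_{c,S}=y_{c,\sigma(S)}$, and each $\sigma f$ is also an
$\Sym$-translate of $f$. Statements that mention only $\Inc$ hold for any
set of indeterminates of this form.

\begin{defn}
An ideal $I$ is \emph{spreadable} if $f\in I\Leftrightarrow\sigma f\in I$
for all $f\in R$ and $\sigma\in\Inc$.
\end{defn}

Invariant ideals are spreadable. For distinct finite sets write $T\prec S$
if the largest element of their symmetric difference lies in $S$. This
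total order refines inclusion and is preserved by $\Inc$, and the subsets
of $[n]$ form an initial segment. We order the $y_{c,S}$ first by $S$ and
then by $c$.

\begin{prop}\label{prop:charset}
Let $\pp$ be a spreadable prime. There are a finite set $G\subset\pp$ and a
polynomial $h\notin\pp$ such that every $f\in\pp$, multiplied by a suitable
product of $\Inc$-translates of $h$, lies in the ideal generated by the
$\Inc$-translates of $G$. Moreover, $\dim R_n/(\pp\cap R_n)$ is a
polynomial in $n$ for large $n$, of degree at most the width of $Y$.
\end{prop}

\begin{proof}
Work in the fraction field of $R/\pp$. For $y\in Y$ let
$\delta(y)\in\NN\cup\{\infty\}$ be the degree of $y$ over the subfield
generated by the smaller indeterminates. If it is finite, choose
\[
p_y=h_y\,y^{\delta(y)}+(\text{terms of lower degree in }y)\in\pp,
\qquad h_y\notin\pp,
\]
with coefficients that are polynomials in the smaller indeterminates. For
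$\sigma\in\Inc$ we have $\sigma p_y\in\pp$ and $\sigma h_y\notin\pp$. Hence
$\delta(\sigma y)\leq\delta(y)$.

The \emph{gap vector} of $S=\{s_1<\dots<s_r\}$ is
$(s_1,s_2-s_1,\dots,s_r-s_{r-1})$. Some $\sigma\in\Inc$ maps $S$ to $S'$ if
and only if the gap vector of $S$ is coordinatewise at most that of $S'$.
For each color, apply Dickson's lemma to the gap vectors with the finite
values of $\delta$ appended. We get a finite set $Y_0$ such that every $y$
with $\delta(y)<\infty$ equals $\sigma y_0$ for some $y_0\in Y_0$ with
$\delta(y_0)\leq\delta(y)$, and therefore with $\delta(y_0)=\delta(y)$. Let
$G=\{p_y\mid y\in Y_0\}$ and $h=\prod_{y\in Y_0}h_y$.

Take $f\in\pp$ and pseudo-divide it by the polynomials $\sigma p_{y_0}$,
treating the indeterminates from the largest downward. This multiplies $f$
by factors of translates of $h$. It leaves a remainder in $\pp$ whose
degree in each $y$ is less than $\delta(y)$. By the definition of $\delta$
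and induction on the largest indeterminate, the monomials with these degree
bounds are linearly independent modulo $\pp$. So the remainder is zero.

The dimension of $R_n/(\pp\cap R_n)$ is the number of $y_{c,S}$ with
$S\subset[n]$ and $\delta(y_{c,S})=\infty$. For each color their gap
vectors are the points with coordinate sum at most $n$ in a fixed downward
closed subset of $\NN^{k_c}$. Up to a shift, their number is the cumulative
Hilbert function of a monomial quotient in $k_c$ variables.
\end{proof}

For $E\subset R$ let $\VV(E)$ be the set of spreadable primes containing
$E$. These are the closed sets of a topology. We will also use that the
prime ideals of any ring $R$ form a closed, hence compact, subset of the
product space $\{0,1\}^R$. The spreadable primes form a closed subset of
it.

\begin{prop}\label{prop:noeth}
Every $E\subset R$ has a finite subset $E_0$ with $\VV(E_0)=\VV(E)$. Thus
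the space of spreadable primes is Noetherian.
\end{prop}

\begin{proof}
Say that a closed set has \emph{finite type} if it equals $\VV(E')$ for a
finite $E'$. By compactness, if an intersection of closed sets is contained
in $\VV(f)$, then so is the intersection of finitely many of them. This has
two consequences. If $\VV(E)$ has finite type, then $E'$ can be chosen
inside $E$. And if the intersection of a chain of closed sets has finite
type, then it equals a member of the chain.

If the proposition fails, Zorn's lemma therefore gives a minimal closed set
$Z$ that is not of finite type. It is nonempty. A union of two sets of
finite type has finite type, so $Z$ is irreducible. Hence the intersection
$\pp$ of its members is a spreadable prime, and $Z=\VV(\pp)$. Take $G$ and
$h$ from Proposition~\ref{prop:charset}. Since $\VV(\pp\cup\{h\})$ is a
proper subset of $Z$, it equals $\VV(E_1\cup\{h\})$ for a finite
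$E_1\subset\pp$.

Let $\qq\in\VV(G\cup E_1)$. If $h\in\qq$, then $\qq\in Z$ by the choice of
$E_1$. If $h\notin\qq$, then $\qq$ contains no $\Inc$-translate of $h$, so
it contains $\pp$ by Proposition~\ref{prop:charset}. Thus
$Z=\VV(G\cup E_1)$, a contradiction.
\end{proof}

The following form of Ramsey's theorem connects spreadable primes with
arbitrary solutions. It holds over any coefficient ring.

\begin{lemma}\label{lem:ramsey}
For every prime $\qq\subset R$ there is a spreadable prime $\qq^*$ with the
following property. For each finite $E\subset R$ there is a
$\sigma\in\Inc$ such that $f\in\qq^*\Leftrightarrow\sigma f\in\qq$ for all
$f\in E$.
\end{lemma}

\begin{proof}
Fix a nonprincipal ultrafilter on $\NN$. Declare $f\in R_n$ to lie in
$\qq^*$ if for almost all $i_1$, for almost all $i_2>i_1$, \dots, for
almost all $i_n>i_{n-1}$, the substitution $t\mapsto i_t$ takes $f$ into
$\qq$. Quantifiers for indices that do not occur in $f$ can be omitted. So
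the condition does not depend on $n$ and is the same for $f$ and its
$\Inc$-translates. Ultrafilter quantifiers commute with negation and finite
conjunction. This shows that $\qq^*$ is a prime ideal with the stated
property.
\end{proof}

In particular, $f\in\qq^*$ if all $\Inc$-translates of $f$ lie in $\qq$,
and $f\notin\qq^*$ if none does. The two primes contain the same
polynomials in the indeterminates of width zero.

\begin{thm}\label{thm:basis}
Let $Y$ have any width.
\begin{enumerate}[\rm(i)]
\item Every invariant prime $\pp\subset K[Y]$ equals $\ideal G:h^\infty$
for a finite set $G$ and some $h\notin\pp$. The dimension of
$R_n/(\pp\cap R_n)$ is eventually a polynomial in $n$.
\item Every ascending chain of invariant primes stabilizes.
\item Every invariant ideal $I$ has a finite subset $G$ such that for each
$f\in I$ some product of translates of $f$ lies in $\ideal G$.
\end{enumerate}
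\end{thm}

\begin{proof}
Proposition~\ref{prop:charset} gives $\pp\subset\ideal G:h^\infty$, and the
reverse inclusion holds because $\pp$ is invariant and prime. Part (ii)
follows from Proposition~\ref{prop:noeth}, since $\pp$ is the smallest
element of $\VV(\pp)$. For (iii) choose a finite $G\subset I$ with
$\VV(G)=\VV(I)$. If no product of translates of $f\in I$ lies in
$\ideal G$, then some prime $\qq\supset\ideal G$ contains no translate of
$f$. Now $\qq^*$ contains $G$ but not $f$, which is impossible.
\end{proof}

For the ideal of cycles in Example~\ref{ex:intro}, part (iii) holds with
$G=\{y_{12}y_{21}\}$: multiply a cycle by its reverse.

\section{Tools and examples}\label{sec:tools}

The proof of Proposition~\ref{prop:charset} does not tell us when all
generators have been found. For algorithms we need a certificate that can
be checked in one truncation and proves solvability in all of them.

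In this section and the next, $K$ is a field or $\ZZ$. We think of $Y$ as
given and of a second set $X$, of width $k$, as unknown. Put $R=K[Y]$ and
$R'=K[Y\cup X]$.

To solve for $X$ at some indices we may have to look at $Y$ at auxiliary
indices. To make room for them, cut $\NN$ into consecutive blocks
$B_0,B_1,B_2,\dots$ of a common length $\ell$. For finite $S\subset\NN$ put
\[
S^+=B_0\cup\bigcup_{i\in S}B_i,\qquad S^\flat=\{\min B_i\mid i\in S\},
\]
and let $R_{S^+}$ be the subring of $R$ with indices in $S^+$. For
$f\in R'$, let $f^\flat$ be obtained by replacing every $y_{c,S}$ by
$y_{c,S^\flat}$ and leaving $X$ unchanged.

\begin{defn}\label{def:formula}
A \emph{triangular formula} $\Phi$ for $X$ over $Y$ consists of the
following data.
\begin{enumerate}[(a)]
\item A block length $\ell$.
\item A finite ordered list of colors of width at most $k$, including those
of $X$, each declared \emph{free} or \emph{bound}. We write $\xi_{a,S}$ and
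$z_{b,S}$ for the indeterminates of free and of bound colors. Every element
of $X$ is one of these.
\item For $0\leq r\leq k$, a polynomial
$D_r\in R_{[r]^+}[\xi_{a,T}\mid T\subset[r]]$ and one of its coefficients
$h_r\in R_{[r]^+}$.
\item For each bound color $b$, of width $r$ say, a polynomial
\[
p_b=D_r\,z_{b,[r]}^{e_b}+(\text{terms of lower degree in }z_{b,[r]}),
\qquad e_b\geq1.
\]
It has coefficients in $R_{[r]^+}$ and involves only $\xi_{a,T}$ and
$z_{b',T}$ with $T\subset[r]$, where $b'\leq b$ if $T=[r]$.
\end{enumerate}
\end{defn}

An increasing map $\sigma$ \emph{relabels} these data. It acts as usual on
the indices of $\xi$ and $z$, and on $R$ by fixing $B_0$ and moving $B_i$
to $B_{\sigma(i)}$. Relabeling $[r]$ as $S$ gives polynomials $D_S$ and
$p_{b,S}$. A polynomial is \emph{reduced} if its degree in every $z_{b,S}$
is less than $e_b$.

Fix a finite system of equations $E\subset R'_w$. For $f\in E$,
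pseudo-divide $f^\flat$ by the $p_{b,T}$ with $T\subset[w]$, from the
largest $z_{b,T}$ downward. This gives an identity
\begin{equation}\label{eq:division}
D\,f^\flat=\sum_{b,T}u_{b,T}\,p_{b,T}+\rho_f
\end{equation}
in $R[\xi,z]$, where $D$ is a product of polynomials $D_T$ and $\rho_f$ is
reduced. Let $G_\Phi\subset R$ be the finite set of coefficients of all the
$\rho_f$, and put $h_\Phi=h_0h_1\cdots h_k$. Both can be computed from
$\Phi$ and $E$. They are conditions on $Y$ under which the formula solves
the system.

\begin{prop}\label{prop:sound}
Let $R\to Q$ be a ring homomorphism that sends all $\Inc$-translates of
$G_\Phi$ to zero and all $\Inc$-translates of $h_\Phi$ to units. Then there
are a ring $A\supset Q$ and values for $X$ in $A$ such that
$(\sigma f)^\flat=0$ for all $f\in E$ and $\sigma\in\Inc$.
\end{prop}

\begin{proof}
Every $D_S$ has a coefficient that becomes a unit in $Q$. By McCoy's
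theorem a zero divisor in a polynomial ring is annihilated by a nonzero
constant, so $D_S$ is not a zero divisor in $Q[\xi]$. Thus $Q$ embeds in
the ring $Q'$ obtained from $Q[\xi]$ by inverting all $D_S$. Over $Q'$ the
$p_{b,S}$ form a triangular system with invertible leading coefficients.
Hence
\[
A=Q'[z]/(p_{b,S}\mid b,S)
\]
is a free $Q'$-module on the reduced monomials in $z$, and $Q\subset A$.
Relabel \eqref{eq:division} by $\sigma$. The right side becomes zero in $A$
and $D$ becomes a unit, so $(\sigma f)^\flat=0$.
\end{proof}

\begin{example}
Let $E=\{y_{12}-x_1x_2,\ y_{21}-x_1x_2\}$ and $\ell=3$, so that
$\min B_1=4$ and $\min B_2=7$. Use two bound colors, a new color $z$ of
width zero and the color of $x$, with
\[
p_z=y_{23}\,z^2-y_{12}y_{13},\qquad
p_x=y_{12}y_{13}\,x_1-y_{23}y_{14}\,z .
\]
The formula extracts one square root on the block $B_0$ and then solves
linearly for each $x_i$. Here $h_\Phi=y_{12}y_{13}y_{23}$. Up to monomial
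factors, $G_\Phi$ consists of $y_{12}y_{13}y_{47}-y_{14}y_{17}y_{23}$ and
the same binomial with $y_{74}$ in place of $y_{47}$.
\end{example}

\section{Equivariant parametrizations}\label{sec:param}

We now show that every spreadable solution is accounted for by a triangular
formula. Fix a spreadable prime $\pp'\subset R'$ and put $\pp=\pp'\cap R$.

Membership in $\pp'$ depends only on the relative order of the indices. So
we can use any linearly ordered set $\Lambda$ as index set and obtain a
prime ideal in the corresponding polynomial ring. Let $F'_\Lambda$ be the
fraction field of the quotient, and $F_\Lambda$ the subfield generated over
$K$ by the indeterminates $y$. An increasing map $\Lambda\to\Lambda'$
induces a field embedding $F'_\Lambda\to F'_{\Lambda'}$ that carries
$F_\Lambda$ into $F_{\Lambda'}$.

Take $\Lambda=(\NN\cup\{0\})\times\NN$, ordered lexicographically. It
consists of \emph{infinite} blocks $B_i=\{i\}\times\NN$, and we define
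$S^+$ and $S^\flat$ as before. Inside $F'_\Lambda$ put
\[
\Omega=F_\Lambda,\qquad \Omega_S=F_{S^+},\qquad \Omega'_S=F'_{S^+}.
\]
Relabeling $S$ as another set of the same size induces an isomorphism of
the fields $\Omega'_S$, compatible with the subfields $\Omega_S$ and
$\Omega'_T$ for $T\subset S$. Define two composita,
\[
\Omega'_{\prec S}=\Omega\cdot\prod_{T\prec S}\Omega'_T,
\qquad
\Omega'_{\partial S}=\Omega_S\cdot\prod_{T\subsetneq S}\Omega'_T .
\]
The first contains everything that is known before we reach $S$. The second
contains only what is known on the blocks of $S$. The next lemma says that
the difference does not matter.

\begin{lemma}\label{lem:disjoint}
If elements of $\Omega'_S$ are linearly dependent over $\Omega'_{\prec S}$,
then they are linearly dependent over $\Omega'_{\partial S}$.
\end{lemma}

\begin{proof}
Let $\sum_j\lambda_ja_j=0$ be a nontrivial relation with
$a_j\in\Omega'_S$. After clearing denominators, each $\lambda_j$ is a sum
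of products of elements of $\Omega$ and of fields $\Omega'_T$ with
$T\prec S$. Choose a finite set $\Delta\subset\Lambda$ such that these
elements lie in $F_\Delta$ and $F'_{\Delta\cap T^+}$, respectively, and
such that all $a_j$ lie in $F'_{\Delta\cap S^+}$.

Define $\varphi\colon\Delta\to S^+$ as follows. It is the identity on
$\Delta\cap S^+$. For $i\notin S\cup\{0\}$, let $i^-$ be the largest
element of $S\cup\{0\}$ below $i$. Move the points of $\Delta\cap B_i$ into
$B_{i^-}$, beyond all of $\Delta\cap B_{i^-}$, keeping the order of all
moved points. This is possible because a block has no last element. The map
$\varphi$ is increasing, so it induces a field embedding
$F'_\Delta\to\Omega'_S$. This embedding fixes the $a_j$ and sends
$F_\Delta$ into $\Omega_S$.

Let $T\prec S$, and let $s\in S\setminus T$ be the largest element of the
symmetric difference. The elements of $T$ above $s$ lie in $S$, so their
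blocks stay in place. The blocks of the elements below $s$ stay or move to
the left. Hence $\varphi(\Delta\cap T^+)$ misses $B_s$, and
$F'_{\Delta\cap T^+}$ is sent into $\Omega'_{S\setminus\{s\}}$. Therefore
$\sum_j\varphi(\lambda_j)a_j=0$ is a nontrivial relation over
$\Omega'_{\partial S}$.
\end{proof}

The fields $\Omega'_S$ need not be finitely generated. Only finitely many
of their elements are relevant, however, and we select them by descending
induction on $|S|$.

\begin{prop}\label{prop:complete}
There are a triangular formula $\Phi$ with $h_\Phi\notin\pp$ and values
$\bar\xi_{a,S},\bar z_{b,S}\in\Omega'_S$ with the following properties.
\begin{enumerate}[\rm(i)]
\item The value of $x_{c,S}\in X$ is the residue of $x_{c,S^\flat}$.
\item All $p_{b,S}$ vanish at these values.
\item The reduced monomials in $\bar\xi,\bar z$ are linearly independent
over $\Omega$.
\end{enumerate}
Here the blocks of length $\ell$ are identified with the initial segments
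of the infinite blocks. For every finite system $E\subset\pp'$ we have
$G_\Phi\subset\pp$.
\end{prop}

\begin{proof}
We build finite lists $Z_r\subset\Omega'_{[r]}$, whose entries will be the
colors of width $r$. Initially $Z_r$ consists of the residues of the
$x_{c,[r]^\flat}$ for the colors of $X$ of width $r$. Treat
$r=k,k-1,\dots,0$ in turn. Choose from $Z_r$ a transcendence basis
$\bar\xi_1,\dots,\bar\xi_u$ of $\Omega'_{\partial[r]}(Z_r)$ over
$\Omega'_{\partial[r]}$, and call the other entries
$\bar z_1,\dots,\bar z_v$. Let $P_b$ be the minimal polynomial of
$\bar z_b$ over
\[
\Omega'_{\partial[r]}(\bar\xi_1,\dots,\bar\xi_u,\bar z_1,\dots,\bar z_{b-1}),
\]
and let $e_b$ be its degree. Besides these generators and elements of
$\Omega_{[r]}$, the coefficients of the $P_b$ involve finitely many
elements of fields $\Omega'_T$ with $T\subsetneq[r]$. Relabel each such
element into $\Omega'_{[|T|]}$ and append it to $Z_{|T|}$. Only lists that
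have not yet been treated are changed, so the process ends with finite
lists. Relabeling defines $\bar\xi_{a,S}$ and $\bar z_{b,S}$ for all $S$,
and (i) holds.

For a fixed $S$, the reduced monomials in the $\bar\xi_{a,S}$ and
$\bar z_{b,S}$ are linearly independent over $\Omega'_{\partial S}$ by
construction. By Lemma~\ref{lem:disjoint} they remain so over
$\Omega'_{\prec S}$. This field contains $\Omega$ and all values attached
to sets $T\prec S$. Induction on the largest set occurring in a relation
now proves (iii).

The coefficients of $P_b$ lie in the field generated over
$L_r=\Omega_{[r]}(\bar\xi_{a,T}\mid T\subset[r])$ by the $\bar z_{b',T}$
with $T\subsetneq[r]$, or with $T=[r]$ and $b'<b$. By induction on $r$ and
$b$ these generators are algebraic over $L_r$. So the coefficients are
polynomials in them, with coefficients in $L_r$. Clear denominators in all
$P_b$ of width $r$ with one polynomial $D_r$ in the $y$ and the $\xi$ whose
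value is nonzero. This gives polynomials $p_b$ as in
Definition~\ref{def:formula} that satisfy (ii). Some coefficient $h_r$ of
$D_r$ has nonzero residue. Only finitely many indices have been used, so
they lie in the first $\ell$ places of their blocks for some $\ell$. This
completes $\Phi$, and $h_\Phi\notin\pp$.

Finally, let $f\in E$ and evaluate \eqref{eq:division} at our values. By
(i), $f^\flat$ becomes the residue of an increasing translate of $f$, which
is zero. By (ii), $\rho_f$ then vanishes as well. By (iii), all its
coefficients lie in $\pp$.
\end{proof}

The case without given indeterminates answers \quest{P}.

\begin{thm}\label{thm:param}
Let $K$ be a field. For every spreadable prime $\pp\subset K[X]$, and in
particular for every invariant prime, there is a triangular formula over
$Y=\emptyset$ such that
\[
A=K(\xi)[z]/(p_{b,S}\mid b,S)
\]
is a field and $\pp$ is the kernel of the natural map $K[X]\to A$. Thus, at
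the generic point of $\pp$, the coordinate $x_{c,S}$ is an algebraic
function of the independent variables $\xi_{a,T}$ with $T\subset S$, and
this function is the same for all $S$ up to relabeling.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:complete} with $\Omega=K$. By (iii) the
$\bar\xi$ are algebraically independent, so by (ii) evaluation defines a
map $A\to F'_\Lambda$. It is injective by (iii), since the reduced
monomials in $z$ span $A$ over $K(\xi)$. Hence $A$ is a domain that is
algebraic over $K(\xi)$, and so it is a field. By (i) and spreadability the
kernel of $K[X]\to A$ is $\pp$.
\end{proof}

For an ideal that is not prime, finitely many parametrizations describe the
patterns that no solution can avoid.

\begin{cor}\label{cor:patterns}
For every invariant ideal $I\subset K[Y]$ over a field there are finitely
many spreadable primes $\pp_1,\dots,\pp_s\supset I$ with the following
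property. For each $n$, every zero of $I$ over an extension field restricts
on some $n$ indices to a zero of some $\pp_i\cap R_n$.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:noeth}, $\VV(I)$ has finitely many irreducible
components $\VV(\pp_i)$. If $\qq$ is the prime of a zero of $I$, then
$\qq^*$ contains some $\pp_i$. Apply Lemma~\ref{lem:ramsey} to a finite
generating set of $\pp_i\cap R_n$.
\end{proof}

\section{Equivariant elimination}\label{sec:elimination}

We call a field \emph{computable} if its elements can be listed and its
arithmetic is effective. Over such a field, and over $\ZZ$, the triangular
formulas can be listed as well. This settles \quest{I}.

\begin{thm}\label{thm:implicit}
Let $\pi\colon K[Y]\to K[X]$ be an equivariant homomorphism over a field
$K$, with $X$ and $Y$ of any width. There are a finite set
$G\subset\ker(\pi)$ and a polynomial $h\notin\ker(\pi)$ such that the
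following hold.
\begin{enumerate}[\rm(i)]
\item $\ker(\pi)=\ideal G:h^\infty$.
\item Consider a zero of $\ideal G$ over an algebraically closed field at
which no translate of $h$ vanishes. Each of its truncations lies in the
image of the corresponding truncation of the parametrization.
\end{enumerate}
If $K$ is computable, then an algorithm computes $G$ and $h$ from $\pi$.
\end{thm}

\begin{proof}
By equivariance, $\pi(y_{c,S})$ involves only indices in $S$. Let $E$
consist of the polynomials $y_{c,[k_c]}-\pi(y_{c,[k_c]})$. Their
$\Inc$-translates are all $y-\pi(y)$ with $y\in Y$. These generate an
invariant prime $\pp'\subset R'$ with $\pp'\cap R=\ker(\pi)$. By
Proposition~\ref{prop:complete}, some triangular formula satisfies
\begin{equation}\label{eq:test}
\pi(G_\Phi)\subset\{0\}\qquad\text{and}\qquad\pi(h_\Phi)\neq0 .
\end{equation}
The algorithm lists formulas until it finds one that passes this test. We
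show that $G=G_\Phi$ and $h=h_\Phi$ work for every such formula.

Let $Q$ be the localization of $R/\ideal G$ at all translates of $h$.
Proposition~\ref{prop:sound} gives a ring $A\supset Q$ and values $\bar x$
for $X$ in $A$ such that $y_{c,S^\flat}=\pi(y_{c,S})(\bar x)$ for all $c$
and $S$. If $f\in\ker(\pi)$, then $f^\flat=\pi(f)(\bar x)=0$ in $A$, and
hence in $Q$. Since $\Sym$ acts on $Q$ and $f^\flat$ is a translate of $f$,
also $f=0$ in $Q$. Thus $\ker(\pi)\subset\ideal G:h^\infty$. The reverse
inclusion follows from \eqref{eq:test}, because the kernel is an invariant
prime.

For (ii), permute the indices of the point so that its truncation to $[n]$
moves to $[n]^\flat$. Apply Proposition~\ref{prop:sound} with $Q$ the field
of the point. The finitely many equations for a preimage of the truncation
have a solution in a nonzero $Q$-algebra. By Hilbert's Nullstellensatz they
have one in $Q$.
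\end{proof}

Unlike a search through truncations, this algorithm knows when to stop. We
turn to \quest{E}, where the given indeterminates have width zero.

\begin{prop}\label{prop:constants}
Let $K=\ZZ$, let $Y$ have width zero, and let $E\subset R'_w$ be finite.
For $n\geq w$ let $C_n\subset\Spec R$ be the image of the set of primes of
$R'_n$ that contain $\sigma E$ for all increasing maps
$\sigma\colon[w]\to[n]$. One can compute an $N$ such that $C_n=C_N$ for all
$n\geq N$.
\end{prop}

\begin{proof}
Let $W$ be the set of primes of $R'$ containing all $\Inc$-translates of
$E$, and let $C$ be its image in $\Spec R$. Then
$C\subset C_{n+1}\subset C_n$. For a triangular formula put
\[
U_\Phi=\{\mm\in\Spec R\mid G_\Phi\subset\mm,\ h_\Phi\notin\mm\}.
\]
Since $\Inc$ acts trivially on $R$, Proposition~\ref{prop:sound} applies to
the residue field of any $\mm\in U_\Phi$. It shows that $U_\Phi\subset C$.
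Conversely, if $\qq\in W$, then $\qq^*$ is a spreadable prime that contains
$E$ and satisfies $\qq^*\cap R=\qq\cap R$. By
Proposition~\ref{prop:complete}, $\qq\cap R$ lies in some $U_\Phi$.

So every prime of $R'$ either omits a translate of an element of $E$ or
lies over some $U_\Phi$. These conditions are open in $\{0,1\}^{R'}$, and
by compactness finitely many of them suffice. Every prime of $R'_n$ is the
restriction of a prime of $R'$. Hence there are $N$ and
$\Phi_1,\dots,\Phi_s$ with
\begin{equation}\label{eq:cover}
C_N\subset U_{\Phi_1}\cup\dots\cup U_{\Phi_s}.
\end{equation}
Any inclusion of this form implies $C_N=C$.

The inclusion \eqref{eq:cover} says that finitely many explicit systems of
equations and inequations over $\ZZ$ have no solution in any field. After
adjoining inverses for the inequations, this means that certain explicit
ideals contain $1$, which is witnessed by polynomial identities. Search
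through all $N$, all finite lists of formulas and all identities. The
search ends with a valid $N$.
\end{proof}

We return to the notation of the introduction.

\begin{thm}\label{thm:extension}
There is a computable function $N=N(Y,w,d,m)\geq m+w$ with the following
property. Let $K$ be any algebraically closed field, and let $G\subset R_w$
consist of polynomials of degree at most $d$. Let $I_n\subset R_n$ be the
ideal generated by the $S_n$-orbits of the elements of $G$. Then for every
zero of $I_N$ and every $n\geq N$, there is a zero of $I_n$ that has the
same coordinates with indices in $[m]$.
\end{thm}

\begin{proof}
Let $e$ be the number of monomials of degree at most $d$ in $R_w$. The span
of $G$ is spanned by $e$ polynomials. So it suffices to treat the
specializations of the system $\widetilde G$ of $e$ polynomials over $\ZZ$
whose coefficients are new indeterminates.

Regard these coefficients and the indeterminates of $R_m$ as given, of
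width zero. Regard every other $y_{c,S}$ as an unknown with color
$(c,S\cap[m])$ and index set $S\setminus[m]\subset\{m+1,m+2,\dots\}$. Let
$E$ be the set of $S_{m+w}$-translates of elements of $\widetilde G$. For
$n\geq m+w$, its translates under the increasing maps
$\{m+1,\dots,m+w\}\to\{m+1,\dots,n\}$ are exactly the $S_n$-translates of
elements of $\widetilde G$. Let $N$ be $m$ plus the number computed in
Proposition~\ref{prop:constants}.

A zero of $I_N$ assigns values in $K$ to the given indeterminates, and so
determines a prime $\mm$. By the proposition, the fiber over $\mm$ of the
$n$-th truncated system is nonempty for all $n\geq N$. It remains nonempty
after extending the residue field of $\mm$ to $K$. Since it is of finite
type, it has a point over $K$.
\end{proof}

\begin{cor}\label{cor:radical}
Let $K$ be any field, and let $G$, $I_n$ and $N$ be as in
Theorem~\ref{thm:extension}. Then
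\[
\sqrt{\ideal G}\cap R_m=\sqrt{I_N}\cap R_m .
\]
If $K$ is computable, then for finite $G,G'\subset R$ it is decidable
whether $\ideal G=R$ and whether $\ideal{G'}\subset\sqrt{\ideal G}$.
\end{cor}

\begin{proof}
The ideal $\ideal G$ is the union of the $I_n$. Over the algebraic closure
of $K$, the zero sets of all $I_n$ with $n\geq N$ have the same projection
to the coordinates of $R_m$. This proves the equality. Membership in
$\sqrt{I_N}$ is decided with ordinary Gr\"obner bases, and it suffices to
test $1$ and the elements of $G'$.
\end{proof}

With the basis theorem we can drop the assumption that the equations form
finitely many orbits, at the price of effectivity.

\begin{cor}\label{cor:chains}
Let $K$ be algebraically closed, and let $I_n\subset R_n$ be an ascending
chain of ideals whose union $I$ is invariant. For each $m$, the projections
of the zero sets of the $I_n$ to the coordinates of $R_m$ are eventually
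equal.
\end{cor}

\begin{proof}
Treat the indices in $[m]$ as part of the colors, as in the proof of
Theorem~\ref{thm:extension}, so that $\Inc$ acts only on the larger
indices. By Proposition~\ref{prop:noeth} there is a finite $G\subset I$
with $\VV(G)=\VV(I)$ for this action. Take $N$ for $G$ from
Theorem~\ref{thm:extension}, and choose $N'\geq N$ such that $I_{N'}$
contains all $S_N$-translates of $G$.

Let $\mm\subset R_m$ be the maximal ideal of the projection of a zero of
$I_{N'}$. By the theorem, $\mm$ and $\ideal G$ generate a proper ideal of
$R$. Choose a prime $\qq$ above it. Then $\qq^*$ contains $\mm$ and $G$,
hence $\mm$ and $I$. So the projected point extends to a zero of every
$I_n$.
\end{proof}

\begin{example}\label{ex:ramsey}
The width $N$ must depend on the degree. Over $\mathbb C$ take the orbits
of
\[
y_{12}-y_{21},\qquad\prod_{a=1}^d(y_{12}-a),\qquad
u_{123}(y_{12}-y_{13})+v_{123}(y_{12}-y_{23})-1 .
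\]
The $n$-th truncation has a zero if and only if the edges of the complete
graph on $[n]$ can be colored with $d$ colors without a monochromatic
triangle. So $N$ is at least the corresponding Ramsey number.
\end{example}

\begin{remark}
Theorem~\ref{thm:extension} fails over the real numbers. The equations
$x_i^2+u_i^2=t$ and $(x_i-x_j)^2=1+v_{ij}^2$ have a real solution with
indices in $[n]$ exactly when $4t\geq(n-1)^2$. It also fails for systems
that are only invariant under the shift $i\mapsto i+1$. Over $\mathbb C$,
the equations $x_{i+1}=x_i+1$ and $x_iu_i=1$ exclude a new value of $x_1$
at every step.
\end{remark}

\section{Conclusion}\label{sec:conclusion}

The divergence in the no hope theorem comes from tables with vanishing
entries, and it disappears on the torus. Theorems~\ref{thm:basis}
and~\ref{thm:implicit} show that every irreducible symmetric variety
behaves in this way, with the translates of one polynomial $h$ in the role
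of the entries. Away from their zeros the variety has finitely many
equations up to symmetry, and for a polynomial parametrization these can be
computed. Theorem~\ref{thm:extension} shows that, even on the boundary,
solvability of a symmetric system is decided in a finite truncation.

\medskip

Our algorithms are exhaustive searches, and we have no explicit upper bound
for $N$. It would be interesting to know whether, for $Y$ of fixed width,
it is bounded by a tower of exponentials of fixed height, as the Ramsey
numbers are. A second question concerns \quest{I}. The lattice generators
of \cite{KKL} have a width that does not depend on the degree of the
monomial. We do not know whether the width of $G$ in
Theorem~\ref{thm:implicit} can be bounded in terms of $X$ and $Y$ alone.
Example~\ref{ex:ramsey} rules out such a bound for \quest{E}, but its ideal
is not the kernel of a parametrization.

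\end{document}
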